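\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\vphi}{\varphi}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
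\newcommand{\fP}{\mathfrak{P}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Poles and commensurability]{On poles of Eisenstein series and commensurability of isospectral hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid asked whether hyperbolic manifolds with the same length spectrum are commensurable. We prove that this is so for cusped hyperbolic $3$-manifolds, with any number of cusps, provided that one of them has integral traces and an invariant trace field of degree $n\geq4$ with Galois group $S_n$. Such manifolds are never arithmetic. The same conclusion holds for the Laplace spectrum, and among these manifolds the trace field and the poles of the Eisenstein series already determine the commensurability class. The main ingredient is a theorem saying that the algebraic relations common to the scattering matrices of all even weights are generated by linear ones.
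\end{abstract}

\maketitle

\section*{Introduction}
Two hyperbolic manifolds are commensurable if they have isometric finite covers. The constructions of Vign\'eras \cite{Vi} and Sunada \cite{Su} show that the length spectrum does not determine a hyperbolic manifold, but the pairs they produce are commensurable, and Reid \cite{Re92,Re14} asked whether this is always the case. For arithmetic manifolds of dimension two and three the answer is positive, by work of Reid \cite{Re92} and of Chinburg, Hamilton, Long and Reid \cite{CHLR}. See Prasad and Rapinchuk \cite{PR} for higher dimensions, and Katz and McReynolds \cite{KM} for recent refinements. These proofs recover a number field and an algebra from the spectrum, and such data do not determine the commensurability class of a non-arithmetic manifold. For non-arithmetic $3$-manifolds the question has remained open. Futer and Millichap \cite{FM} gave evidence for a negative answer, constructing incommensurable manifolds of volume about $N$ whose length spectra agree up to length $N$.

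A manifold with cusps has a further spectral invariant, the poles of its Eisenstein series. Kelmer \cite{Ke} extended Selberg's results \cite{Se} on the distribution of these poles, and used them to show that the length spectrum of a cusped $3$-manifold determines its volume and its number of cusps. Isospectral cusped manifolds that are not isometric were constructed in \cite{GR,Li}.

In this paper we use the poles to recover the commensurability class. By a cusped manifold we mean a non-compact quotient $X_\G=\G\bs\mathbb{H}^3$, where $\G<\PSL_2(\bbC)$ is a torsion free lattice. We write $\mathrm{m}_\G(\ell)$ for the number of primitive closed geodesics of length $\ell$, and $\vphi_\G(s)$ for the scattering determinant. The invariant trace field of $\G$ is the number field $\kk=\bbQ(\tr^2\gamma:\gamma\in\G)$. Call a number field \emph{generic} if it has degree $n\geq4$ and its Galois group is $3$-transitive on the $n$ embeddings, for example if this group is $S_n$. Call $X_\G$ \emph{generic} if $\kk$ is generic and the traces of $\G$ are algebraic integers.

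\begin{thm}\label{t:1}
Let $X_{\G_1}$ be a generic cusped manifold and let $X_{\G_2}$ be any cusped manifold. Assume that one of the following holds.
\begin{enumerate}
\item $\mathrm{m}_{\G_1}(\ell)=\mathrm{m}_{\G_2}(\ell)$ for all but finitely many $\ell$.
\item The two manifolds have the same Laplace eigenvalues, and $\vphi_{\G_1},\vphi_{\G_2}$ have the same poles, with multiplicities.
\end{enumerate}
Then $X_{\G_1}$ and $X_{\G_2}$ are commensurable.
\end{thm}

We deduce this from a result that involves only the scattering determinants.

\begin{thm}\label{t:2}
Let $X_{\G_1},X_{\G_2}$ be generic cusped manifolds with the same invariant trace field. If $\vphi_{\G_1}$ and $\vphi_{\G_2}$ have the same poles, with multiplicities, then the manifolds are commensurable. More generally, it is enough that for $\Re(s)$ large
\begin{equation}\label{e:hyp}
\frac{\vphi_{\G_1}(s)}{\vphi_{\G_2}(s)}=r(s)\,x_0^{-s}\sum_{x\in\bbQ_{>0}}b_xx^{-s}
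\end{equation}
with a rational function $r$ and some $x_0>0$.
\end{thm}

The entries of the scattering matrix record the sizes of the horoballs seen from each cusp. To prove Theorem \ref{t:2} we must pass from the determinant to the entries, and then from sizes of horoballs to their positions. Both steps rest on the following result. For $m\in\bbZ$ let $\phi(s,m)$ be the scattering matrix attached to the character of weight $m$ of the rotation group of the cusp.

\begin{thm}\label{t:3}
Let $X$ be a finite disjoint union of cusped manifolds with the same generic invariant trace field. There is a diagonal matrix $D$, given by the cusp shapes in \eqref{e:rho}, such that for all $s$ outside a countable set the matrices $D^k\phi(s,2k)D^k$, $k\in\bbZ$, are Zariski dense in the projective space that they span.
\end{thm}

We prove this by comparing the usual functional equation with that of Eisenstein series twisted by a Galois conjugate of $\G$. The span in Theorem \ref{t:3} is then a linear space whose inverse is again linear, and it is classical that this gives a Jordan structure (see, e.g., \cite{Je}). We apply this to congruence covers of $X_{\G_1}\sqcup X_{\G_2}$, and use the Jordan product to match the positions of horoballs modulo large primes.

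\begin{rem}
Being generic depends only on the commensurability class, and by Bass's theorem the traces are integral whenever there is no closed essential surface \cite[Chapter 5]{MR}. For instance, the complement of the two-bridge knot $6_1$, whose field is quartic of discriminant $257$, is generic, and so are all of its finite covers.
\end{rem}

\begin{rem}
We do not settle Reid's question in full. The method says nothing about closed manifolds, and Theorem \ref{t:3} uses in an essential way that the cusp shapes are not imaginary quadratic.
\end{rem}

\section{Scattering matrices and Zeta functions}
\subsection{Scattering matrices}
We refer to \cite{MR} for trace fields. After conjugation $\G\subset\PGL_2(\kk)$. For each of the $\kappa$ cusps choose $g_j\in\PGL_2(\kk)$ sending $\infty$ to that cusp. The stabilizer of $\infty$ in $g_j^{-1}\G g_j$ consists of the translations $n(u)$ by a lattice $\Lambda_j\subset\kk$ of covolume $v_j$, and we arrange that $\bbQ\Lambda_j=\bbQ+\bbQ\tau_j$.

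A M\"obius map that does not fix $\infty$ has the form
\[\gamma(x)=a-\frac1{\lambda(x+d)},\]
and we write $a(\gamma),\lambda(\gamma),d(\gamma)$ for its parameters. Here $\lambda=c^2$, where $c$ is the lower left entry of a lift to $\SL_2$. The inverse has parameters $(-d,\lambda,-a)$. If $y=d(\gamma)+a(\gamma')\neq0$ then
\begin{equation}\label{e:prod}
a(\gamma\gamma')=a(\gamma)-\frac1{\lambda(\gamma)y},\qquad\lambda(\gamma\gamma')=\lambda(\gamma)\lambda(\gamma')y^2,
\end{equation}
and if $y=0$ then $\gamma\gamma'$ is affine with slope $\lambda(\gamma')/\lambda(\gamma)$.

Let $\cC(\G)$ be the set of double cosets $\gamma\in\Lambda_i\bs g_i^{-1}\G g_j/\Lambda_j$ not fixing $\infty$, for all $i,j$. We say that $\gamma$ starts at $i$ and ends at $j$, and we let $M_\gamma$ be $(v_iv_j)^{-1/2}$ times the matrix unit $E_{ij}$. Put
\[B(s,m)=\sum_{\gamma\in\cC(\G)}|\lambda|^{-s}(\lambda/|\lambda|)^mM_\gamma,\qquad\Re(s)>2.\]
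This matrix is symmetric and $\phi(s,m)=\pm\pi(s-1+|m|)^{-1}B(s,m)$. For a disjoint union we take the block diagonal sum. We use the following standard facts \cite{Wa,Mu}. The matrix $B(s,m)$ is meromorphic of finite order and
\begin{equation}\label{e:FE}
B(s,m)B(2-s,-m)=\pm\pi^{-2}\big((s-1)^2-m^2\big)I.
\end{equation}
The residue of $B(s,0)$ at $s=2$ is a positive multiple of $(\sqrt{v_iv_j})_{ij}$. Applied to finite covers, this says that the terms of $B(s,0)$ equidistribute in every finite quotient of $\G$ as $s\to2$. For $m\neq0$, the Maass--Selberg relations show that $B(s,m)$ is holomorphic and $O(|s|+|m|)$ in $1\leq\Re(s)\leq3$, uniformly in $m$.

\subsection{Generic fields}
Assume that $\kk$ is generic. Write $x^{(1)}=x$, $x^{(2)}=\bar x$ and $x^{(3)}=\sigma(x)$ for three distinct embeddings, where $\sigma\in\mathrm{Aut}(\bbC)$. By $2$-transitivity every $x\in\kk\setminus\bbQ$ generates $\kk$, so $\kk\cap\bbR=\bbQ$. Also $x\bar x\in\bbQ$ implies $x\in\bbQ$, since then $x^{(1)}x^{(2)}=x^{(1)}x^{(3)}$. Hence the absolute value identifies $\kk^*/\pm1$ with a group $|\kk^*|$ of positive reals. With indices modulo $3$, put
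\[w_l(j)=\tau_j^{(l+1)}-\tau_j^{(l+2)}\neq0,\qquad\alpha_j(x)=\sum_{l=1}^3w_l(j)x^{(l)}.\]
If $\alpha_j(x)=0$ then, by $3$-transitivity, all the conjugates of the point $(\tau_j,x)$ are collinear. So the kernel of $\alpha_j$ on $\kk$ is $\bbQ\Lambda_j$. For $\gamma$ from $i$ to $j$ set $\alpha(\gamma)=\alpha_i(a(\gamma))$, $\delta(\gamma)=\alpha_j(d(\gamma))$, and
\begin{equation}\label{e:rho}
D_j=\frac{w_2(j)}{w_1(j)},\qquad D=\diag(D_j),\qquad\varrho(\gamma)=D_iD_j\,\lambda/\bar\lambda.
\end{equation}
We call $\varrho(\gamma)$ the \emph{class} of $\gamma$. If $\gamma,\gamma'$ have the same class, then $\lambda(\gamma')/\lambda(\gamma)$ lies in one of finitely many cosets of $\bbQ^*$, determined by their cusps. The matrices in Theorem \ref{t:3} are scalar multiples of
\[B_k(s)=D^kB(s,2k)D^k=\sum_\gamma\varrho(\gamma)^k|\lambda|^{-s}M_\gamma.\]

Let $\cD$ be the field of formal series $\sum b_xx^{-s}$, with $x\in|\kk^*|$ and finitely many terms below any bound. The order of a series is the least $\log x$ that occurs. Each character $\omega$ of $|\kk^*|$ gives an automorphism $x^{-s}\mapsto\omega(x)x^{-s}$ of $\cD$, which we call a twist. A rational expression in $s$ and in convergent series is determined by its expansion in $\cD(s)$. So the rank of a matrix of such meromorphic functions is the same over $\cD(s)$, over the meromorphic functions, and at a \emph{generic} $s\in\bbC$, meaning one outside a countable set. We use this freely.

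\begin{lem}\label{l:mono}
Let $\Psi=rL$ be meromorphic of finite order, with $r$ rational and $L$ a Dirichlet series converging absolutely in a half plane. If $\Psi(s)\Psi(s_0-s)=1$ for some real $s_0$, and all zeroes and poles of $\Psi$ are real, then $L$ has a single term.
\end{lem}
\begin{proof}
There are no zeroes or poles for $|s|$ large, so $\Psi=r_1e^g$ with $r_1$ rational and $g$ a polynomial. If $x^{-s}$ is the leading term of $L$, then $e^gx^s$ and its inverse grow at most polynomially in a right half plane. So $e^gx^s$ is constant, and $x^sL$ is rational, hence constant.
\end{proof}

In particular, \eqref{e:hyp} holds when the two determinants have the same poles.

\subsection{Zeta functions of Selberg and Ruelle}
With $\ell+i\theta$ running over the complex lengths of primitive closed geodesics, let $R(s)=\prod(1-e^{-s\ell})$ and
\[Z_m(s)=\exp\Big(-\sum\sum_{j\geq1}\frac{e^{ijm\theta}e^{-sj\ell}}{j\,|1-e^{-j(\ell+i\theta)}|^2}\Big).\]
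Put $Z_\pm=Z_1Z_{-1}$, $\vphi_0=\vphi_\G$ and $\vphi_\pm(s)=\det\phi(s,1)\det\phi(s,-1)$. Comparing logarithms gives
\begin{equation}\label{e:R}
R(s)=Z_0(s)Z_0(s+2)/Z_\pm(s+1).
\end{equation}
We need the following result of Gon and Park \cite[Theorem 4.6]{GP} (see also \cite{Pf,Ke}).

\begin{prop}\label{p:GP}
For $*\in\{0,\pm\}$ the function $Z_*$ is meromorphic. Off the real axis, its divisor consists of a part on $\Re(s)=1$ that is invariant under $s\mapsto2-s$, and of zeroes at the poles of $\vphi_*$, with the same multiplicities. Hence all zeroes and poles of $Z_*(2-s)/(Z_*(s)\vphi_*(s))$ are real.
\end{prop}

\section{Proof of Theorem 1}
We show that the assumptions of Theorem \ref{t:2} hold. In case (2), Lemma \ref{l:mono} shows that $\vphi_{\G_1}/\vphi_{\G_2}$ is $(s-1)^{\kappa_2-\kappa_1}$ times an exponential, and the functional equation gives $\kappa_1=\kappa_2$. Closed geodesics enter the Selberg trace formula with positive weights, so the two manifolds have the same set of lengths. Thus in both cases every length of $\G_2$, apart from multiples of finitely many numbers, is a length of $\G_1$.

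We first compare the trace fields $\kk_1,\kk_2$, by a Galois argument of the kind used in \cite{CHLR,PR}. Let $\infty$ be a cusp of $\G_2$, with lattice $\Lambda$, and let $\gamma\in\G_2$ have $x=a+d\notin\bbR$. Then $\tr(\gamma n(u))=c(x+u)$. Write $\epsilon=e^{\ell+i\theta}$ for the multiplier of $\gamma n(u)$, so that $\epsilon+\epsilon^{-1}=\lambda(x+u)^2-2$. The discriminant of this equation is $P(u)=\lambda(\lambda(x+u)^2-4)$ up to squares. The polynomials $P,\bar P$ are square free and not proportional. By Hilbert's irreducibility theorem, for $u\in\Lambda\cap\bbQ$ outside a set of density zero, there is an automorphism over the Galois closure of $\kk_1\kk_2$ that fixes $\epsilon$ and inverts $\bar\epsilon$. Discarding another set of density zero, we have $\epsilon\bar\epsilon=\epsilon_1\bar\epsilon_1$ for a multiplier $\epsilon_1$ of $\G_1$. Applying the automorphism and comparing absolute values gives $\epsilon/\bar\epsilon=(\epsilon_1/\bar\epsilon_1)^{\pm1}$. Therefore $\epsilon^2\in\{\epsilon_1^2,\bar\epsilon_1^2\}$.

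It follows that $c(x+u)$ is integral for two consecutive values of $u$, so $\tr\gamma$ is integral. If $a+d$ is real, apply this to $\gamma n(u_0)$ and $\gamma n(2u_0)$ with $u_0\in\Lambda\setminus\bbR$. So $\G_2$ has integral traces. Next, $\G_2$ is Zariski dense in the restriction of scalars of $\PGL_2$ from $\kk_2$, so we can choose $\gamma$ such that $x$ generates $\kk_2$. Then $\epsilon^2+\epsilon^{-2}$ generates $\kk_2$ for all but finitely many $u$, and so $\kk_2$ lies in $\kk_1$ or in $\bar\kk_1$. These fields have no proper subfield other than $\bbQ$. Replacing $X_{\G_2}$ by its mirror image if necessary, we get $\kk_1=\kk_2=\kk$.

It remains to prove \eqref{e:hyp} in case (1). Let $\Phi_*$ be the quotient of the functions $\vphi_*$ of the two manifolds. The quotient $F$ of their Ruelle functions is a finite product, so $F(-s)/F(s)$ has no zeroes or poles. By \eqref{e:R} and Proposition \ref{p:GP}, Lemma \ref{l:mono} applies to $\Phi_0(s)\Phi_0(s+2)/\Phi_\pm(s+1)$. Let $L_m$ be the quotient of the two series $\det B(s,m)$, divided by its leading term. We obtain
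\[L_0(s)L_0(s+2)=L_1(s+1)L_{-1}(s+1).\]
The group $|\kk^*|$ is free, so there is a homomorphism $x\mapsto\lambda_x\in\kk^*$ with $|\lambda_x|=x$. Then
\[\log L_0=\sum a_xx^{-s},\qquad\log L_{\pm1}=\sum b_x(\lambda_x/x)^{\pm1}x^{-s},\qquad a_x,b_x\in\bbQ,\]
and so $a_x(\lambda_x\bar\lambda_x+1)=b_x(\lambda_x+\bar\lambda_x)$. If $a_x\neq0$, then $|\lambda_x-b_x/a_x|^2$ is rational, and hence $\lambda_x\in\bbQ$. This is \eqref{e:hyp}.\qed

\section{Proof of Theorem 2}
We work with $X_{\G_1}\sqcup X_{\G_2}$. For a block diagonal matrix $x=x_1\oplus x_2$ put $\str x=\tr x_1-\tr x_2$ and $\sdet x=\det x_1/\det x_2$. The assumption \eqref{e:hyp} enters only through the following statement, which is proved together with Theorem \ref{t:3} in Section \ref{s:lin}.

\begin{prop}\label{p:iso}
If \eqref{e:hyp} holds and $s$ is generic, then $\str(xy)=0$ for all $x$ in the span of the $B_k(s)$ and all $y$ in the span of the $B_k(2-s)$.
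\end{prop}

Since $\kk$ is not quadratic, the $\G_i$ are not arithmetic. By Margulis's theorem their commensurators $\Delta_i\subset\PGL_2(\kk)$ are lattices. We choose scaling matrices for the cusps of $\Delta_i$ first, so that each stabilizer is generated by translations and possibly $x\mapsto-x$. For a cusp $j$ of $\G_i$ over the cusp $\bar\jmath$ of $\Delta_i$ we take $g_j\in\Delta_ig_{\bar\jmath}$ and $\tau_j=\tau_{\bar\jmath}$. As the traces are integral, the lift of $\Delta_i$ to $\SL_2$ spans an order. Hence the entries of all our double cosets have bounded denominators, and so do $\lambda$, $\lambda a$ and $\lambda d$.

\subsection{Congruence covers}
Let $L$ be a Galois number field containing $\kk$, the numbers $\sqrt{w_l(j)}$, and the entries of the lifts to $\SL_2$ of $\Delta_1,\Delta_2$ and the $g_j$. Choose an automorphism of $L$, of order a power of $3$, that sends $x^{(l)}$ to $x^{(l+1)}$ for $l$ modulo $3$. By Chebotarev's theorem it is the Frobenius at infinitely many primes $\fP$. Let $\fP$ be such a prime, lying over $\fp$ in $\kk$ and over a sufficiently large prime $p$. Then $\fp$ has norm $q=p^3$, and as $n\geq4$ there is another prime $\fp_0$ of $\kk$ over $p$. Let $\Tr$ be the trace from $\kk_\fp$ to $\bbQ_p$.

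For $\gamma$ from $i$ to $j$ put $\hat\gamma(x)=w_1(i)\gamma(x/w_1(j))$. The degree of $L_\fP$ over $\kk_\fp$ is odd, so $\hat\gamma$ lies in $K=\PSL_2(\cO_\fp)$. We have
\[\Tr a(\hat\gamma)=\alpha(\gamma),\qquad\Tr d(\hat\gamma)=\delta(\gamma),\qquad\lambda(\hat\gamma)/\mathrm{Frob}\,\lambda(\hat\gamma)=\varrho(\gamma).\]
In these coordinates each $\Lambda_j$ is dense in the group $U$ of translations of trace zero. We use $\chi$ for characters of $\bbF_q^*/\bbF_p^*$, a group of odd order, and extend them to $\kk_\fp^*/\bbQ_p^*$. Then $\chi(\lambda(\hat\gamma))$ depends only on the class of $\gamma$. So does $v_\fp(\lambda)-v_{\fp_0}(\lambda)$, since $p$ is large. By strong approximation \cite{We}, the closure of $\G_i$ in the finite adelic group contains $\PSL_2(\cO_\fp)\times\PSL_2(\cO_{\fp_0})$.

For $\nu\geq0$ let $\cH_\nu$ be the convolution algebra of $U$-bi-invariant measures on $K_\nu=\PSL_2(\cO/\fp^\nu)$ with values in block diagonal matrices. Pushing forward to a lower level is a homomorphism, and lifting identifies $\cH_\nu$ with an ideal at every higher level. Let $[\hat\gamma]$ be the uniform probability measure on $U\hat\gamma U$. Up to a constant factor, the matrix $B_k(s)$ of the two principal congruence covers of level $\fp^\nu$ is convolution by
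\begin{equation}\label{e:Bnu}
\sum_\gamma\varrho(\gamma)^k|\lambda|^{-s}M_\gamma[\hat\gamma].
\end{equation}
Let $\cV_\nu(s)\subset\cH_\nu$ be the span of these measures. Its elements satisfy $x(g^{-1})=x(g)^t$, and it pushes forward onto the corresponding space at each lower level.

Each Dirichlet coefficient of \eqref{e:Bnu} is a finite sum of exponentials in $k$. So, over $\cD$, the space $\cV_\nu$ is also spanned by the \emph{class sums}
\[x_\varrho=\sum_{\varrho(\gamma)=\varrho}|\lambda|^{-s}M_\gamma[\hat\gamma].\]
In particular it contains \eqref{e:Bnu} with $\bar\varrho$ in place of $\varrho$, whence $\cV_\nu(\bar s)=\overline{\cV_\nu(s)}$. By Theorem \ref{t:3} and \eqref{e:FE}, inversion maps $\cV_\nu(2-s)$ birationally to $\cV_\nu(s)$. Its derivative at $x^{-1}$ is $y\mapsto-xyx$. Fix a generic $s$ with $\Re(s)=1$ and drop it from the notation. Polarizing, we get
\begin{equation}\label{e:J}
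x\bar yz+z\bar yx\in\cV_\nu\qquad(x,y,z\in\cV_\nu),
\end{equation}
and Proposition \ref{p:iso} says that $\str(x\bar y)=0$ on $\cV_0$.

\subsection{Elements of bounded level}
Let $\cI\subset\cV_0$ and $\cS\subset\cV_1$ consist of the elements whose lifts lie in $\cV_\nu$ for every larger $\nu$. The product \eqref{e:J} lies in $\cI$, or in $\cS$, as soon as one of its factors does. The big cell of $K_1$ is the set of maps not fixing $\infty$. For $x\in\cH_1$, let $\chi\cdot x$ be the product of $x$ with the function that is $\chi(\lambda)$ on the big cell and zero elsewhere. Let $\uu$ be the uniform probability measure on $K_1$.

\begin{lem}\label{l:mult}
If $x\in\cS$ and $\chi\neq1$, then $\chi\cdot x\in\cV_1$.
\end{lem}
\begin{proof}
We may work over $\cD$. A \emph{relation} is a linear form on some $\cH_\nu$ that kills all class sums, viewed as a locally constant function on $K$. The relations at a given level are spanned by those whose coefficients are minors of the matrix of class sums. We call these basic.

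Let $\ell$ be a basic relation of level one. Write $\ell=\sum_{j\geq0}\ell_j$, where $\ell_j$ collects the terms $|\lambda|^{-s}$ with $v_\fp(\lambda)=j$, and put $\ell_j=0$ for $j<0$. For each $N$ the function
\[g\mapsto\chi(\lambda(g))\,\ell_{N-v_\fp(\lambda(g))}(g)\]
is locally constant. Its value on $x_\varrho$ is a multiple of the part of $\ell(x_\varrho)$ of valuation $N$, so it is a relation, and it kills the lift of $x$. Over a point of $K_1$ outside the big cell, the unit part of $c$ is equidistributed on each level set of $v_\fp(c)$. As $\chi^2\neq1$, these points contribute nothing. Hence $\ell_N(\chi\cdot x)=0$, and we sum over $N$.
\end{proof}

\begin{lem}\label{l:e}
There is a nonzero $e\in\cI$ such that $E_\chi=e\,(\bar\chi\cdot\uu)$ lies in $\cS$ for every $\chi$.
\end{lem}
\begin{proof}
We first note that the class sums converge at $s=2$. Shifting a contour shows that $\sum_\gamma\exp(-|\lambda|/X)(\lambda/\bar\lambda)^m$ is $O(|m|X^{3/2})$ for $m\neq0$, and it is $O(X^2)$ for $m=0$. Using a Fej\'er kernel of order $X^{1/4}$, we see that a class has $O(X^{7/4})$ elements with $|\lambda|\leq X$.

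By finite dimensionality it is enough to find $e$ for a single level $\nu$. We need a nonzero solution over $\cD$ of the linear equations $\ell(e\uu)=\ell(E_\chi)=0$, with $\ell$ a basic relation of level $\nu$. Say that a series has degree $\omega$ if all of its terms $|\lambda|^{-s}$ have $\lambda/\bar\lambda=\omega$. The $(i,j)$ entries of $x_\varrho$ have degree $\varrho/D_iD_j$. So the coefficient of $e_{ij}$ in one of our equations has degree $\omega_\ell D_iD_j$, for some $\omega_\ell$. Every maximal minor of the system therefore has a degree, that is, it is supported on a single coset of $\bbQ^*$. It converges absolutely at $s=2$.

Let $\Sigma$ be a finite set of primes of $\kk$ that contains $\fp_0$ but not $\fp$, and twist by $\prod_{\fq\in\Sigma}z_\fq^{v_\fq(\lambda)}$ with $0<z_\fq<1$. For $s>2$ the twisted relations kill the twisted class sums. Add up the latter with the weights $\chi(\lambda(\hat\gamma))t^{v_\fp(\lambda)-v_{\fp_0}(\lambda)}$, where $|t|=1$, multiply by $s-2$, and let $s\to2$. By equidistribution and strong approximation the limit is
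\[f(t)\,e(z)\,\chi(\lambda(g))\,t^{v_\fp(\lambda(g))}\,dg.\]
Here $dg$ is Haar measure on $K$, the matrix $e(z)\neq0$ is independent of $t$ and $\chi$, and the scalar $f(t)$, which comes from $\fp_0$, is nonzero near $t=1$. So the twisted relations, evaluated at $s=2$, kill $e(z)\chi(\lambda)t^{v_\fp(\lambda)}dg$ for $t$ near $1$, and hence for all $|t|\leq1$ by analyticity. Taking $t=0$, and also $t=1$ with $\chi=1$, we see that $e(z)$ solves the twisted system at $s=2$.

Thus every maximal minor vanishes at $s=2$ after each such twist. Up to sign, the elements of a coset of $\bbQ^*$ are distinguished by their valuations at the primes other than $\fp$. So all the minors vanish identically.
\end{proof}

\subsection{An intertwining operator}
Let $\psi_0(x)=\exp(2\pi ix/p)$ on $\bbF_p$ and $\psi=\psi_0\circ\Tr$ on $\bbF_q$. For $x\in\cH_1$ and $\xi\in\bbF_p$ put
\[\hat x(\xi,\chi)=\int\psi(\xi a)\chi(\lambda)\,dx.\]
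An integrand written in $a,\lambda,d$ is always integrated over the big cell. One written in $t,b$ is integrated over the affine maps $y\mapsto ty+b$. From \eqref{e:prod} we find, for $\chi\neq1$ and $\xi\neq0$,
\begin{equation}\label{e:E}
\widehat{xE_\chi}(\xi,\chi)\doteq\hat x(\xi,\bar\chi)\,e,\qquad\widehat{xE_\chi}(0,\chi)\doteq\int\bar\chi(t)\,dx\;e,
\end{equation}
where $\doteq$ is equality up to a nonzero constant. The first constant comes from the Gauss sum $\sum_y\chi^2(\lambda y)\psi(-\xi/\lambda y)$. Also $\widehat{E_\chi x}(\xi,\cdot)=0$ for $\xi\neq0$, because $E_\chi$ is left invariant under all translations.

For $u\in\bbF_q^*$ let $J_\chi(u)=\sum_{y\in\bbF_q^*}\chi^2(y)\psi(y+u/y)$, the classical Bessel function of a principal series of $K_1$. Define an operator $T_\chi(x)$ on functions on $\bbF_p^*$ by the kernel
\[T_\chi(x)(\xi,\eta)=\frac1q\int\psi(\xi a+\eta d)\chi(\lambda)J_\chi(\xi\eta/\lambda)\,dx+\int_{t=\eta/\xi}\psi(\xi b)\,dx.\]
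For $x\in\cV_1$ it satisfies
\begin{equation}\label{e:sym}
T_\chi(x)(\xi,\eta)^t=T_\chi(x)(-\eta,-\xi).
\end{equation}
Suppose that $\omega\in\cH_1$ is supported on the big cell and $\hat\omega(0,\chi)=0$. Use \eqref{e:prod} and expand in additive characters of $y$. Since $\omega$ is $U$-invariant, only frequencies in $\bbF_p$ contribute. For $x\in\cV_1$ and $\xi\neq0$ this gives
\begin{align}
\widehat{x\omega}(\xi,\chi)&=\sum_{\eta\neq0}T_\chi(x)(\xi,\eta)\,\hat\omega(\eta,\chi),\label{e:T1}\\
\int\chi(t)\,d(x\omega)&=\frac1q\sum_{\eta\neq0}\hat x(-\eta,\bar\chi)^t\,\hat\omega(\eta,\chi).\label{e:T2}
\end{align}

\begin{prop}\label{p:GH}
For $p$ large there are operators $G,H$ from functions $\bbF_p^*\to\cD^{\kappa_1}$ to functions $\bbF_p^*\to\cD^{\kappa_2}$, not both zero, such that
\[G\,T_\chi(x_\varrho)_1=T_\chi(x_\varrho)_2\,H\qquad\text{for all $\varrho$ and all $\chi\neq1$.}\]
\end{prop}
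\begin{proof}
This is a rank condition, so it is enough to find such operators over $\bbC$ at our generic $s$, for all $x\in\cV_1$. Let $\cR$ be the space of matrix valued functions $\hat x(\cdot,\chi)$ on $\bbF_p^*$, with $x\in\cV_1$. It does not depend on $\chi$, because $\chi(\lambda)$ is constant on classes. Put $\cA=\cR\bar ee$. Note that $\bar e$ is the adjoint of $e$.

\emph{Step 1: $\cA\neq0$.} Otherwise all of $\cR$ kills a nonzero vector, and so it kills a vector $v$ over $\cD$, which we take of order $0$. Choose $V$, independent of $p$, such that $B(s,0)^{-1}$ has order greater than $-V$. For $p$ large there are fewer than $p$ elements $\gamma$ with $\log|\lambda|\leq V$, and they all lie in the big cell. The sum of $|\lambda|^{-s}\psi_0(\xi\alpha(\gamma))M_\gamma v$ over them has order greater than $V$ for all $\xi\neq0$. It has fewer than $p$ frequencies, so the same holds for $\xi=0$. Then $B(s,0)v$ has order greater than $V$, a contradiction.

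\emph{Step 2: for $f\in\cA$ and $\chi\neq1$ there is $x\in\cV_1$, supported on the big cell, with $\hat x(0,\chi)=0$ and $\hat x(\cdot,\chi)=f$ on $\bbF_p^*$.} Choose $\chi_0\neq1,\chi$ and write $f=\hat y(\cdot,\chi_0)\bar ee$ with $y\in\cV_1$. With $E=E_{\chi_0}$, put $x'=y\bar EE+E\bar Ey\in\cS$. By \eqref{e:E}, $\hat x'(\xi,\chi_0)\doteq f(\xi)$ for $\xi\neq0$. The matrix $b=\hat x'(0,\chi_0)$ is the total mass of $\chi_0\cdot x'$, so $b\in\cV_0$ by Lemma \ref{l:mult}.

We claim that $b\in\cI$. Let $z\in\cV_0$ be orthogonal to $\cI$ for the form $\tr(x\bar y)$. Pairing $z$ with $z\bar ee+e\bar ez\in\cI$ gives $\|z\bar e\|^2+\|\bar ez\|^2=0$. Since $b$ has the form $X\bar ee+e\bar eY$, it is orthogonal to $z$, which proves the claim. By Lemma \ref{l:mult}, both $(\chi_0\bar\chi)\cdot x'$ and $\bar\chi\cdot(b\uu)$ lie in $\cV_1$, and a linear combination of them is the required $x$.

In particular $\cA\subset\cR$. Since $\bar ee$ is Hermitian, right multiplication by it is bijective on $\cA$, and $\cA$ contains every element of $\cR$ of the form $Xe$.

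\emph{Step 3.} Write $f^\sharp(\xi)=\overline{f(-\xi)}$ and $\cB=\cA^\sharp e$. Let $f\in\cA$ and $\chi\neq1$. Conjugating Step 2, we find $\omega\in\overline{\cV_1}$, supported on the big cell, with $\hat\omega(0,\chi)=0$ and $\hat\omega(\cdot,\chi)=f^\sharp$. For $x\in\cV_1$ put $z=x\omega E_{\bar\chi}+E_{\bar\chi}\omega x\in\cS$. By \eqref{e:E} and \eqref{e:T1} we have $\hat z(\cdot,\bar\chi)\doteq T_\chi(x)f^\sharp e$ on $\bbF_p^*$. Hence
\begin{equation}\label{e:BA}
T_\chi(x)\cB\subset\cA.
\end{equation}
Also $\hat z(0,\bar\chi)\in\cV_0$ by Lemma \ref{l:mult}, so $\str(\hat z(0,\bar\chi)\bar e)=0$. The two terms of $z$ contribute equally, by transposition. Thus \eqref{e:E} and \eqref{e:T2} give $\sum_\xi\str\big(f'(\xi)^t\,\overline{f(\xi)\bar ee}\big)=0$ for all $f'\in\cR$. It follows that the two blocks of any $f\in\cA$ have the same norm. So both projections $f\mapsto f_1$ and $f\mapsto f_2$ are injective on $\cA$.

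\emph{Step 4.} On functions with values in the first block, consider the symmetric bilinear form
\[\langle f,f'\rangle=\sum_\xi\tr\big(\bar e_1f(-\xi)^tf'(\xi)\big).\]
By \eqref{e:sym} the first block of $T=T_\chi(x)$ is self-adjoint for it. For $f,f'\in\cA$, the number $\langle(f^\sharp e)_1,f_1'\rangle$ is the Hermitian product of $f'_1$ with $(f\bar ee)_1$. So the form pairs $\cB$ and $\cA$ perfectly. Define $G(f_1+h)=f_2$ for $f\in\cA$ and $h\perp\cB_1$, and $H(f_1+h)=f_2$ for $f\in\cB$ and $h\perp\cA_1$. By \eqref{e:BA}, $T_1$ maps $\cA_1^\perp$ into $\cB_1^\perp$, and hence $GT_1=T_2H$. By Steps 1 and 3, $G\neq0$. Finally, $T$ acts on each column separately, so a suitable component of $(G,H)$ acts on vector valued functions.
\end{proof}

\begin{lem}\label{l:Kl}
If $\lambda\in\bbF_q\setminus\bbF_p$, the functions $z\mapsto J_\chi(z/\lambda)$ with $\chi\neq1$ span all functions on $\bbF_p^*$.
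\end{lem}
\begin{proof}
By Fourier inversion in $\chi$, the span contains all differences of the functions $S_y(z)=\sum_{t\in\bbF_p^*}\psi(ty+z/\lambda ty)$, $y\in\bbF_q^*$. If $m=\Tr(y)\Tr(1/\lambda y)$ is nonzero, then $S_y(z)$ is the Kloosterman sum $\Kl(mz)$. For some $y$ exactly one of the two traces vanishes, and then $S_y=-1$. The functions $\Kl(mz)+1$, $m\in\bbF_p^*$, span everything, since their sum is $p$ and the Mellin coefficients of $\Kl$ are squares of Gauss sums.

It remains to see that every $m\neq0$ occurs. Let $y_l,u_l$ be the conjugates of $y,1/\lambda$. We need an $\bbF_p$-point on the plane cubic
\[(y_1+y_2+y_3)(u_1y_2y_3+u_2y_3y_1+u_3y_1y_2)=m\,y_1y_2y_3.\]
A cubic with no such point is a union of three conjugate lines. On $y_3=0$ our cubic is $u_3y_1y_2(y_1+y_2)$, and similarly on the other sides of the coordinate triangle. So each of the three lines would pass through exactly one vertex, and they would be the lines $y_l+y_{l+1}=0$. This forces $u_1=u_2=u_3$, contrary to assumption.
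\end{proof}

\subsection{Matching horoballs}
Define $\cC(\Delta_1)$ like $\cC(\G_1)$, using the translation lattices of $\Delta_1$. There is a natural map $\cC(\G_1)\to\cC(\Delta_1)$, which preserves $\lambda,\alpha,\delta$ and $\varrho$. For $\gamma\in\cC(\Delta_1)$ let $M_\gamma$ be the sum of the matrices $M$ over its fibre. Let $\G_0\subset\G_1$ be a normal subgroup of finite index in $\Delta_1$. By a \emph{coset} we mean a set $\Xi=g_{\bar\imath}^{-1}\G_0hg_{\bar\jmath}$ with $h\in\Delta_1$. The entries of $M_\gamma$ count the translates $n(u)\gamma n(u')$ in $g_i^{-1}\G_1g_j$, so $M_\gamma$ depends only on the coset of $\gamma$.

Call an element $\gamma$ ending at $\bar\jmath$ \emph{isolated} if there is no $\tilde\gamma\in\cC(\Delta_1)$ ending at $\bar\jmath$, of the same class, with $|\lambda(\tilde\gamma)|\leq|\lambda(\gamma)|$ and $d(\tilde\gamma)-d(\gamma)\in\bbQ\Lambda_{\bar\jmath}\setminus\Lambda_{\bar\jmath}$.

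\begin{prop}\label{p:match}
After possibly exchanging $\G_1$ and $\G_2$, there are a coset $\Xi$, a cusp $i'$ of $\G_2$, and infinitely many of our primes $\fP$, each with elements $C_0\in\bbF_p^*$ and $b_0\in\bbF_p$, with the following property. Let $\gamma\in\Xi$ be isolated with $\varrho(\gamma)\neq1$. Then for all but finitely many of these primes there is $\gamma'\in\cC(\G_2)$, starting at $i'$, such that
\[\varrho(\gamma')=\varrho(\gamma),\qquad|\lambda(\gamma')|\leq|\lambda(\gamma)|,\qquad\alpha(\gamma')\equiv C_0\alpha(\gamma)+b_0\pmod\fP.\]
\end{prop}
\begin{proof}
Scale $(G,H)$ so that the least order of an entry is $0$. By \eqref{e:sym}, transposition exchanges the roles of $G$ and $H$ together with those of $\G_1$ and $\G_2$. So we may assume, for infinitely many $\fP$, that $G$ has a nonzero constant term. Let $G_\pm(\xi)$ be the constant term of $G(\xi,\pm C_0\xi)$, where $C_0$ is chosen so that $G_+\neq0$.

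For $\gamma\in\cC(\Delta_1)$ put $N_\gamma=G_+M_\gamma+G_-M_{\gamma^-}$. Here $\gamma^-$ is the map $x\mapsto-\gamma(x)$, and the second term is omitted if the starting cusp has no rotation. Some $N_\gamma$ is nonzero. Indeed, let $\Pi$ be the projection to the cusps over a given cusp of $\Delta_1$. If all $N_\gamma$ vanished, summing over those starting there would give $(G_++(-1)^mG_-)\Pi B(s,m)_1=0$ for $m=0,1$, again with $G_-$ omitted if there is no rotation. As $B$ is invertible, this would give $G_+=0$. Passing to a subsequence of primes, we fix a coset $\Xi$ and an entry $(i',j)$ of $N_\gamma$, $\gamma\in\Xi$, which is a nonzero function $N(\xi)$. Write $N$ as a combination of as few additive characters as possible, and let $b_0$ be one of the frequencies.

Let $\gamma$ be as in the statement and let $p$ be large in terms of $\gamma$. Then $\varrho(\gamma)\not\equiv1$, so $\lambda(\hat\gamma)$ is not in $\bbF_p$ modulo $\fp$. Each $\beta$ of the same class with $|\lambda(\beta)|\leq|\lambda(\gamma)|$ has $\lambda(\hat\beta)\equiv r_\beta\lambda(\hat\gamma)$ with $r_\beta\in\bbF_p^*$. By Lemma \ref{l:Kl}, for each $z\in\bbF_p^*$ some complex linear combination of the $T_\chi(x_\varrho)$ has the kernel
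\[\sum_\beta|\lambda(\beta)|^{-s}M_\beta\,\psi_0\big(\alpha(\beta)\xi+\delta(\beta)\eta\big)\mathbf{1}_{\xi\eta=zr_\beta},\]
up to terms of order greater than $\log|\lambda(\gamma)|$. Apply Proposition \ref{p:GH} and take the entry $(\xi,\eta)$, with $z=C_0\xi\eta$. Up to such terms,
\begin{multline*}
\sum_{\beta\in\cC(\Delta_1)}|\lambda(\beta)|^{-s}G(\xi,C_0r_\beta\xi)M_\beta\,\psi_0\big(C_0r_\beta\alpha(\beta)\xi+\delta(\beta)\eta\big)\\
=\sum_{\gamma'\in\cC(\G_2)}|\lambda(\gamma')|^{-s}M_{\gamma'}\,\psi_0\big(\alpha(\gamma')\xi+C_0r_{\gamma'}\delta(\gamma')\eta\big)H(C_0r_{\gamma'}\eta,\eta),
\end{multline*}
where both sums run over the finitely many elements just described.

Take the entry $(i',j)$ and the coefficient of $|\lambda(\gamma)|^{-s}$. As a function of $\xi$, the right side lies in the span of the $\psi_0(\alpha(\gamma')\xi)$ with $\gamma'$ starting at $i'$. As a function of $\eta$, the left side is a combination of boundedly many characters, and these are independent on $\bbF_p^*$. Since $\gamma$ is isolated, only $\gamma$ and $\gamma^-$ contribute to the frequency $\delta(\gamma)$, and its coefficient is $N(\xi)\psi_0(C_0\alpha(\gamma)\xi)$. So this function is a combination of the $\psi_0(\alpha(\gamma')\xi)$. A representation with fewer than $p/2$ characters is unique, and therefore $C_0\alpha(\gamma)+b_0$ is one of the $\alpha(\gamma')$.
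\end{proof}

\subsection{A covering argument}
The function $\alpha$ sees positions only modulo $\bbQ\Lambda$, so we need to control denominators. For a positive integer $R$, call $\gamma$ \emph{$R$-good} if for every rational prime $\varpi$ there are two embeddings of $\kk$ in $\overline\bbQ_\varpi$ at which $|\lambda(\gamma)|\geq|R|$. For such $\gamma$,
\begin{equation}\label{e:den}
\text{if $\beta\in\bbQ\Lambda_j$ and $\beta\lambda(\gamma)$ has bounded denominator, then so does $\beta$.}
\end{equation}
Indeed, two conjugates of $\beta$ determine its coordinates in the basis $1,\tau_j$.

By a \emph{cusp orbit} of a lattice we mean the orbit in $\bbC^2/\pm1$ of a nonzero vector fixed by a parabolic element. The pairs in a cusp orbit with a given nonzero determinant fall into finitely many orbits. So the elements of $\PSL_2(\bbC)$ that send two given independent vectors into a given cusp orbit lie in finitely many cosets of the lattice. Let $\mathbf{e}=(1,0)^t$, so that $\gamma\mathbf{e}=\pm c\,(a,1)^t$. Conjugating $\G_1$, we may assume that the coset $\Xi$ has $g_{\bar\imath}=1$.

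\begin{lem}\label{l:cover}
There is an $R$ with the following property. Let $\Omega$ be a finite union of cusp orbits of lattices, none of which meets $\G_1$ in a subgroup of finite index. Consider the $R$-good isolated $\gamma\in\Xi$ with $\varrho(\gamma)\neq1$ and $\gamma\mathbf{e}\notin\Omega$. Their points $a(\gamma)$ lie in no proper affine $\bbQ$-subspace of $\kk$.
\end{lem}
\begin{proof}
Fix a positive integer $m$ with $n(m)\in\G_0$. We first show that for each $R_0$ there is an $R$ for which the following holds. Let $h_1,\dots,h_N\in\G_0$ be $R_0$-good, and let $f_1,\dots,f_{N'}\in\Xi\cup\G_0$ not fix $\infty$. Assume that $x_{rs}=d(h_r)+a(f_s)\notin\bbQ$ for all $r,s$. Assume also that the $h_r$ are congruent to one another, and likewise the $f_s$, modulo a sufficiently high fixed power of $(2NN')!$. Then all the $h_rn(u)f_s$ are $R$-good for $u$ in some arithmetic progression in $m\bbZ$.

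To see this, note that $c(h_rn(u)f_s)=c(h_r)(A+uC)$, with $C=c(f_s)$ and $A=Cx_{rs}$. Consider an embedding in $\overline\bbQ_\varpi$ at which $|\lambda(h_r)|\geq|R_0|$. Our matrices have determinant one and bounded denominators, so $\max(|A|,|C|)\geq|R_1|$, with $R_1$ depending only on $R_0$. Hence, for a suitable $R$, the bound $|\lambda|\geq|R|$ fails at this embedding for at most one class of $u$ modulo $m\varpi$, or modulo $4m$ if $\varpi=2$. This excludes at most $2NN'$ classes. If $\varpi\leq2NN'$, the congruences show that only two classes need be excluded. So some class is always allowed. For all but finitely many $\varpi$ there is no condition, since $\lambda(h_r)\lambda(f_s)$ is a unit and the conjugates of $x_{rs}$ are integral and pairwise incongruent. The assertion follows from the Chinese remainder theorem.

Apply this first to $hn(u)h$, for a fixed $h\in\G_0$ with $a(h)+d(h)\notin\bbQ$. It gives an $R_0$ for which there are arbitrarily many $R_0$-good $h_r\in\G_0$, congruent to any given modulus, with distinct points $h_r^{-1}\infty$. Let $R$ correspond to this $R_0$.

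Suppose that $\gamma\in\Xi$ is $R$-good and not isolated, with $\tilde\gamma$ as in the definition. By \eqref{e:den}, the ratio $\lambda(\tilde\gamma)/\lambda(\gamma)$ takes finitely many values, and then so does $\beta=d(\tilde\gamma)-d(\gamma)$ modulo $\Lambda_{\bar\jmath}$. Hence $\gamma^{-1}\mathbf{e}$ lies in a fixed finite union $\Omega'$ of cusp orbits of lattices $n(\beta)\Delta'n(-\beta)$, where $\Delta'=g_{\bar\jmath}^{-1}\Delta_1g_{\bar\jmath}$. None of these meets $\Delta'$ in finite index, because $\Delta'$ is its own commensurator and $n(\beta)\notin\Delta'$.

Choose $N'$ larger than the number of orbits in $\Omega$, and $N$ larger than $N'$ times the number of orbits in $\Omega'$. Choose $h_1,\dots,h_N$ as above. Choose $h'_1,\dots,h'_{N'}$ in a deep congruence subgroup of $g_{\bar\jmath}^{-1}\G_0g_{\bar\jmath}$, with distinct points $h'_s\infty$. Let $w\in\Xi$ be such that every $h_rwh'_s$ is $R$-good, and is either not isolated or sends $\mathbf{e}$ into $\Omega$. By the pigeonhole principle, either for some $s$ two of the vectors $(h_rwh'_s)^{-1}\mathbf{e}$ lie in one orbit of $\Omega'$, or for some $r$ two of the vectors $h_rwh'_s\mathbf{e}$ lie in one orbit of $\Omega$. So all such $w$ lie in a finite union $\mathcal{X}$ of sets $\G'y$, with $\G'$ of infinite index in $\G_0$.

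Add to $\mathcal{X}$ the sets $\{w:wh'_s\infty=\infty\}$. Whenever $\G'$ meets $n(m\bbZ)$ nontrivially, also add the finitely many translates of $\G'y$ by $n(m\bbZ)$. Then for $w\notin\mathcal{X}$ only finitely many $n(u)w$, $u\in m\bbZ$, lie in $\mathcal{X}$. Fix $u_0\notin\bbQ$ with $n(u_0)\in\G_0$. By Neumann's lemma \cite{Ne}, a group is not a finite union of cosets of subgroups of infinite index. So there is $w\in\Xi$ with $n(lu_0)w\notin\mathcal{X}$ for $0\leq l\leq NN'$. Replacing $w$ by one of these, we have $x_{rs}\notin\bbQ$ for $f_s=wh'_s$.

It follows that, for some fixed $r,s$ and infinitely many $u$, the element $\gamma=h_rn(u)f_s$ is $R$-good and isolated, with $\gamma\mathbf{e}\notin\Omega$. By \eqref{e:prod}, $\varrho(\gamma)=1$ for at most two values of $u$, and $a(\gamma)=a(h_r)-1/(\lambda(h_r)(x_{rs}+u))$. The conjugates of $x_{rs}$ are distinct, so only finitely many of these points lie in any proper affine subspace.
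\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{t:2}]
Let $\cG$ be the set of $R$-good isolated $\gamma\in\Xi$ with $\varrho(\gamma)\neq1$. By Lemma \ref{l:cover} with $\Omega=\emptyset$, their points $a(\gamma)$ span $\kk$ affinely. Each $\gamma\in\cG$ has only finitely many possible partners $\gamma'$ in Proposition \ref{p:match}. Using two elements with different values of $\alpha$ and passing to a subsequence of primes, we may assume that $C_0,b_0$ are the reductions of fixed $C\in L^*$ and $b\in L$. Then every $\gamma\in\cG$ has a partner with
\[\alpha(\gamma')=C\alpha(\gamma)+b.\]
Hence there is a $\bbQ$-linear isomorphism $\Theta:\kk/\bbQ\Lambda_{\bar\imath}\to\kk/\bbQ\Lambda_{i'}$ with $\alpha_{i'}\circ\Theta=C\alpha_{\bar\imath}$.

We claim that $\Theta$ is multiplication by an element $t\in\kk^*$. Identify $\kk\otimes\bbC$ with $\bbC^n$. By Galois conjugation, the same identity holds for the forms attached to any triple of embeddings. Since $n\geq4$, the kernels of the forms attached to the triples that avoid $l$ intersect in the image of the $l$-th coordinate axis. So $\Theta$ is induced by a unique diagonal matrix. By uniqueness this matrix is Galois equivariant, which proves the claim.

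Thus $a(\gamma')=t\,a(\gamma)+b'+\beta$, with $b'\in\kk$ fixed and $\beta\in\bbQ\Lambda_{i'}$. By \eqref{e:den}, the ratio $\lambda(\gamma')/\lambda(\gamma)$ takes finitely many values, and then so does $\beta$ modulo $\Lambda_{i'}$. So all the vectors $\gamma\mathbf{e}$ with $\gamma\in\cG$ lie in a finite union of cusp orbits of conjugates of $\G_2$. By Lemma \ref{l:cover}, one of these conjugates meets $\G_1$ in a subgroup of finite index.
\end{proof}

\section{Algebraic relations among scattering matrices}\label{s:lin}
It remains to prove Theorem \ref{t:3} and Proposition \ref{p:iso}. The idea is that a twist of $\cD$ preserves all algebraic relations, while the twisted series satisfies a different functional equation.

\subsection{Twisting by a Galois conjugate}
For $m\in\frac12+\bbZ$, the function $\omega_m(\lambda)=(c/|c|)^{2m}\sigma(c)$ is a character of $\kk^*$. Put $A_j=-w_1(j)/w_3(j)$ and
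\[B^\sigma(s,m)=\sum_\gamma\omega_m(\lambda)|\lambda|^{-s}M_\gamma,\qquad Y(s,m)=\sum_\gamma\frac{A_iA_j}{\lambda}\,\omega_m(\lambda)|\lambda|^{-s}M_\gamma.\]
According to the sign of $\omega_m(-1)$, the matrix $B^\sigma(s,m)$ is a twist of $B(s,0)$ or of $B(s,1)$. In particular it is invertible. The following is proved in the appendix.

\begin{prop}\label{p:tw}
These series converge for $\Re(s)$ large and continue meromorphically. We have
\[B^\sigma(2-s,-m)\,W(s,m)=\pm\pi^{-2}\big((s-1)^2-m^2\big)I,\]
where
\[W(s,m)=Z(s,m)+\frac{Y(s,m)}{m-s}+\frac{D\,Y(s,m+2)\,D}{-m-s}.\]
Here $Z=P_0+P_1(B^\sigma)^{-1}P_2$, and each $P_l$ is a series $\sum_\gamma\omega_m(\lambda)|\lambda|^{-s}P_{l,\gamma}$, convergent for $\Re(s)$ large, with matrices $P_{l,\gamma}$ independent of $s$ and $m$.
\end{prop}

Choose $m_0=\pm\frac12$ with $\omega_{-m_0}(-1)=1$, so that $\omega_{m_0}(-1)=-1$. Put
\[X_k=D^kB^\sigma(s,2k-m_0)D^k,\qquad W_k=D^kW(s,2k+m_0)D^k,\]
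and define $Y_k,Z_k$ in the same way as $W_k$. Then $(X_k)$ is the twist of $(B_k)$ by $\omega_{-m_0}$. Likewise $(Y_k)$ is the twist of $(B_k)$ by $\omega_{m_0}(\lambda)/\lambda$, multiplied on both sides by $\diag(A_j)$. By Proposition \ref{p:tw}, $W_k(s)$ is a scalar multiple of $X_{-k}(2-s)^{-1}$, and
\begin{equation}\label{e:W}
W_k=Z_k+\frac{Y_k}{u_1}+\frac{Y_{k+1}}{u_2},\qquad u_1=m_0+2k-s,\quad u_2=-m_0-2k-s.
\end{equation}

We shall use the following observation. Consider a polynomial identity over $\cD(s)$ in $W_k$ and $W_{k+j}$, valid for all $k$, and clear denominators. Each Dirichlet coefficient is then a finite sum of exponentials in $k$, multiplied by polynomials in $s$ and $k$. Such a sum vanishes only termwise. So the identity remains true when the $k$ in $u_1,u_2$ is replaced by an independent variable. If its coefficients lie in $\cD$, then $u_1$ and $u_2$ may be taken to be two independent variables.

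\subsection{Secant lines}
\begin{proof}[Proof of Theorem \ref{t:3}]
For a sequence $F=(F_k)$ of matrices over a field, let $\cT_d(F)$ be the span of the tensors $F_k^{\otimes d}$. For $j\geq0$, say that $F$ has property $(S_j)$ if
\[(tF_k+t'F_{k+j})^{\otimes d}\in\cT_d(F)\qquad\text{for all $d,k,t,t'$.}\]
These properties and the dimensions of the $\cT_d$ are unchanged if we rescale the terms, reverse the sequence, apply a linear isomorphism, extend the field, or apply a field automorphism. By \eqref{e:FE} they are the same for $(B_k)$ and $(B_k^{-1})$. By twisting they are the same for $(X_k^{-1})$ and $(Y_k)$. Replacing $s$ by $2-s$, they are also the same for $(W_k)$.

Work over $\cD(s)$. A linear form that kills all the $W_k^{\otimes d}$ still does so when the $k$ in $u_1,u_2$ is a free variable. Looking at the pole $u_1=0$, we see that it kills all the $Y_k^{\otimes d}$. Hence $\cT_d(Y)\subset\cT_d(W)$. The dimensions agree, so the two spaces are equal. In particular $\cT_d(W)$ is cut out by linear forms with coefficients in $\cD$.

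Property $(S_0)$ is trivial. Assume $(S_j)$. Then $\cT_d(Y)$ contains the $d$-th tensor power of
\[t\Big(Z_k+\frac{Y_k}{u_1}+\frac{Y_{k+1}}{u_2}\Big)+t'\Big(Z_{k+j}+\frac{Y_{k+j}}{u_1+2j}+\frac{Y_{k+j+1}}{u_2-2j}\Big)\]
for independent $u_1,u_2$. If $j=0$, letting $(u_1,u_2)$ tend to $(0,0)$ along lines gives $(S_1)$ for $Y$. If $j>0$, replace $t,t'$ by $tu_1,t'(u_2-2j)$ and set $(u_1,u_2)=(0,2j)$. This gives $(S_{j+1})$ for $Y$. By induction, all of our sequences have all the properties $(S_j)$.

So any homogeneous polynomial that vanishes at all the $B_k$ vanishes at all the $tB_k+t'B_{k'}$. The Zariski closure of the cone over the $B_k$ is therefore closed under addition, and it is a linear space. Equivalently, for every $d$ the space $\cT_d(B)$ is the full $d$-th symmetric power of $\cT_1(B)$. These are rank conditions, so they hold at a generic $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:iso}]
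By \eqref{e:hyp}, $\sdet B(s,0)$ is supported on a single coset of $\bbQ^*$. Twisting by $(\lambda/\bar\lambda)^k$ gives $\sdet B_k=C^k\sdet B_0$ for some $C\in\bbC^*$. So $\sdet B_k(s)\sdet B_{-k}(2-s)$ is independent of $k$, and \eqref{e:FE} forces $\kappa_1=\kappa_2$. Hence $\sdet$ is invariant under scalars, and we also have
\[\sdet Y_k=C^k\sdet Y_0,\qquad\sdet W_k=C^k\sdet W_0.\]
The observation after \eqref{e:W} applies to the second identity, since $C^k$ is one more exponential. Going to the two poles $u_1=0$ and $u_2=0$ gives $\sdet Y_k=\sdet Y_{k+1}$. Thus $C=1$.

By Theorem \ref{t:3}, $\sdet$ is constant on the invertible elements of the span of the $B_k(s)$. Differentiating gives $\str(xy^{-1})=0$ for $x,y$ in this span, and the inverses $y^{-1}$ span the space of the $B_k(2-s)$.
\end{proof}

\appendix
\section{The twisted scattering matrix}
Here we prove Proposition \ref{p:tw}. Eisenstein series with non-unitary twists have been studied for Fuchsian groups, for example in \cite{JO,DM,FP}. We need an explicit constant term in a case where the twist is unipotent at the cusps.

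We may treat one lattice at a time, and we lift all matrices to $\SL_2(\bbC)$. Put $A'_j=A_jD_j$ and $L_j(x)=A_jx+A'_j\bar x$. Since $\alpha_j$ vanishes on $\Lambda_j$, we have $L_j=\sigma$ on $\Lambda_j$. Let $\mu=(\mu_1,\mu_2)=(m-s,-m-s)$, and let $\mu'=(-2-\mu_1,-2-\mu_2)$ be the pair attached to $(2-s,-m)$. Let $\mathcal{F}_\mu$ be the space of $\mathrm{SU}(2)$-finite functions on $\bbC^2\setminus0$ with $f(tv)=t^\mu f(v)$, where $t^\mu=|t|^{-2s}(t/|t|)^{2m}$. Write $r_1,r_2$ for the rows of $g\in\SL_2(\bbC)$. The standard intertwining operator $\mathcal{M}:\mathcal{F}_\mu\to\mathcal{F}_{\mu'}$ is
\[\mathcal{M}f(r_2)=\int_\bbC f(r_1+xr_2)\,dx,\]
and applying it twice gives the scalar $\pm\pi^2/((s-1)^2-m^2)$.

For $f\in\mathcal{F}_\mu$ define two $\bbC^2$-valued functions of $g$ by
\[F'_f=\begin{pmatrix}f(r_2)\\0\end{pmatrix},\qquad F^j_f=\begin{pmatrix}\big(\frac{A_j}{\mu_1}\partial_{r_1}f+\frac{A_j'}{\mu_2}\bar\partial_{r_1}f\big)(r_2)\\f(r_2)\end{pmatrix},\]
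where $\partial_{r_1},\bar\partial_{r_1}$ are the holomorphic and antiholomorphic derivatives in the direction $r_1$. By Euler's identity, both satisfy $F(n(x)g)=n(L_jx)F(g)$. For such a function $F$, attached to the cusp $i$, put
\[E(g;F)=\sum_{\gamma\in\pm\Lambda_i\bs g_i^{-1}\G}\sigma(\gamma)^{-1}F(\gamma g).\]
We have $\|\sigma(\gamma)\|\ll\|\gamma\|^N$ for some $N$. Indeed, along a geodesic the norm grows at most exponentially in the thick part, and a cusp excursion of length $T$ contributes a unipotent matrix of size $O(e^{T})$. Hence all series in this appendix converge for $\Re(s)$ large.

\subsection{The constant term}
The function $n(-L_jx)\sigma(g_j)^{-1}E(g_jn(x)g;F)$ is periodic under $\Lambda_j$. Its mean value is
\[\delta_{ij}F(g)+\frac1{v_j}\sum_\gamma\int_\bbC n(-L_jx)\sigma(\gamma)^{-1}F(\gamma n(x)g)\,dx,\]
where $\gamma$ runs over the double cosets from $i$ to $j$.

First let $a=d=0$, so that $\gamma n(x)g$ has rows $-r_2/c$ and $c(r_1+xr_2)$. Put $h(x)=f(r_1+xr_2)$. For $F=F'_f$ the integrand is $c^\mu\sigma(c)(L_j(x)h,-h)^t$. Now
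\[\partial_{r_1}\mathcal{M}f(r_2)=\int x(\mu_1h-x\,\partial h)\,dx=-\mu_1'\int xh\,dx,\]
and similarly for $\bar\partial_{r_1}$. So the integral is $-c^\mu\sigma(c)F^j_{\mathcal{M}f}$. For $F=F^i_f$, put
\[h'=\frac{A_i}{\mu_1\lambda}\,\partial h+\frac{A_i'}{\mu_2\bar\lambda}\,\bar\partial h.\]
The integrand is $c^\mu\sigma(c)(h/\sigma(\lambda)-L_j(x)h',h')^t$. Integrating by parts, the integral is $c^\mu\sigma(c)\,\varepsilon F'_{\mathcal{M}f}$, where
\[\varepsilon=\frac1{\sigma(\lambda)}+\frac{A_iA_j}{\mu_1\lambda}+\frac{A_i'A_j'}{\mu_2\bar\lambda}.\]

For general $a,d$ we multiply by $n(-a^*)$ before this operation and by $n(-d^*)$ after it, where $a^*=\sigma(a)-L_i(a)$ and $d^*=\sigma(d)-L_j(d)$. Note that $n(t)F^j_f=F^j_f+tF'_f$. So, in the basis $(F',F^j)$, the double coset $\gamma$ contributes $\mathcal{M}$ times
\[\omega_m(\lambda)|\lambda|^{-s}\begin{pmatrix}d^*&\varepsilon-a^*d^*\\-1&a^*\end{pmatrix}.\]
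After conjugation by $\diag(\sqrt{v_j})$, the scattering matrix is $\mathcal{M}$ times
\[S(s,m)=\begin{pmatrix}P_1&P_0+\frac1{\mu_1}Y(s,m)+\frac1{\mu_2}DY(s,m+2)D\\-B^\sigma(s,m)&P_2\end{pmatrix},\]
with series $P_l$ of the form stated in Proposition \ref{p:tw}.

\subsection{The functional equation}
We use the principle of meromorphic continuation \cite[Theorem 2.3]{BL}. It concerns an analytic family of systems of linear equations that is locally of finite type. If the solution is unique on a nonempty open set of parameters, then it is unique for generic parameters and it is meromorphic.

Fix an $\mathrm{SU}(2)$-type. A test function $h\in C_c^\infty(\SL_2(\bbC))$ that is invariant under conjugation by $\mathrm{SU}(2)$ acts on this type, in both $\mathcal{F}_\mu$ and $\mathcal{F}_{\mu'}$, by one scalar $\hat h(s)$. Our system asks for a section of the flat bundle, of this type and of moderate growth, on which each such $h$ acts by $\hat h(s)$, and whose constant terms are $\delta_{ij}F$ plus functions $F',F^j$ with parameter $\mu'$. The series $E(\cdot;F)$ is a solution for $\Re(s)$ large.

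Give the bundle a metric in which the frame $n(L_jx)\diag(y^{1/2},y^{-1/2})$ is orthonormal at height $y$ in the $j$-th cusp. Parallel transport over bounded distances is then uniformly bounded, so each $h$ is a bounded operator on bounded sections. On sections whose constant terms vanish high in the cusps, $h$ produces rapid decay and acts compactly. This is the usual Poisson summation estimate, which is unaffected by the polynomial factor $n(L_jx)$. The constant terms range over a finite dimensional family, so the system is locally of finite type, exactly as in the untwisted case. For $\Re(s)$ large, the difference of two solutions is bounded. It therefore vanishes wherever $|\hat h(s)|$ exceeds the norm of $h$. Taking $h$ with $\hat h(s)$ unbounded as $s\to+\infty$, we get uniqueness on an open set.

So $E$ and $S$ are meromorphic, and so is $Y$, which is a shift of $B^\sigma$ multiplied by diagonal matrices. The series $E(\cdot;F)$ also solves a system with parameter $\mu'$, and generic uniqueness gives
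\[S(2-s,-m)S(s,m)=\pm\pi^{-2}\big((s-1)^2-m^2\big)I.\]
The lower left block of $S(s,m)^{-1}$ is $W(s,m)^{-1}$, and that of $S(2-s,-m)$ is $-B^\sigma(2-s,-m)$. This proves Proposition \ref{p:tw}.\qed

\end{document}
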